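\documentclass[10pt,twoside]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\GW}{\mathbb{G}W}
\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Hyp}{\mathcal{H}}
\newcommand{\sHom}{\underline{\operatorname{Hom}}}
\newcommand{\Vect}{\operatorname{Vect}}
\newcommand{\Indu}{\operatorname{ind}}
\newcommand{\sPerf}{\operatorname{sPerf}}
\newcommand{\Qcoh}{\operatorname{Qcoh}}
\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\quis}{\mathrm{quis}}
\newcommand{\on}{\ \mathrm{on}\ }
\newcommand{\eps}{\varepsilon}
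\newcommand{\ffi}{\varphi}
\newcommand{\Qed}{\hfil\penalty-5\hspace*{\fill}$\square$}
\title[Mayer-Vietoris and the resolution property]{The Mayer-Vietoris principle for Grothendieck-Witt groups and the resolution property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Grothendieck-Witt groups of symmetric bundles satisfy Zariski-Mayer-Vietoris on a quasi-compact and quasi-separated scheme and on its split square-zero thickenings if and only if the scheme has the resolution property. This holds in all characteristics. Sufficiency extends to algebraic stacks with affine diagonal and finite cohomological dimension. We also construct a proper complex variety on which the Mayer-Vietoris sequence fails to be exact already in degree zero.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For a scheme $X$, let $GW_0(X)$ be Knebusch's Grothendieck-Witt ring of vector bundles with a non-singular symmetric form \cite{Kne}. It is the degree zero term of a sequence of $GW_0(X)$-modules $GW_i(X)$, $i\in\Z$. Schlichting proved in \cite[Theorem 1.1]{S} that these groups have a Mayer-Vietoris sequence for open covers, with $2$ not necessarily invertible, provided $X$ has an ample family of line bundles. In this article we determine the hypothesis under which his theorem holds.

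A quasi-compact and quasi-separated scheme has the {\em resolution property} if every quasi-coherent module on it is a quotient of a direct sum of vector bundles. For a quasi-coherent $O_X$-module $M$ we write $X[M]=\Spec(O_X\oplus M)$, where $M^2=0$.

\subsection{Theorem}\label{thm:main}
{\it
For a quasi-compact and quasi-separated scheme $X$, the following are equivalent.
\begin{itemize}
\item[(a)] $X$ has the resolution property.
\item[(b)] For every affine morphism $X'\to X$ and all quasi-compact open $U,V\subset X'$, the restriction maps are part of a long exact sequence of $GW_0(U\cup V)$-modules, $i\in\Z$,
$$\cdots\to GW_{i+1}(U\cap V)\to GW_i(U\cup V)\to GW_i(U)\oplus GW_i(V)\to GW_i(U\cap V)\to\cdots$$
\item[(c)] For every finitely presented $O_X$-module $M$ and all quasi-compact open $U,V\subset X[M]$, the restriction map is part of an exact sequence of $GW_0(U\cup V)$-modules
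\begin{equation}\label{eq:MV0}
GW_1(U\cap V)\to GW_0(U\cup V)\to GW_0(U)\oplus GW_0(V).
\end{equation}
\end{itemize}
}

\noindent
An ample family implies the resolution property, but not conversely. For instance, all separated surfaces over a field have the resolution property \cite{SV}, \cite{Gro12}, and some proper ones have no non-trivial line bundle. Theorem \ref{thm:main} extends the Mayer-Vietoris sequence to such schemes. It also shows that no larger class of quasi-compact and quasi-separated schemes will do, if the class is to be closed under quasi-compact open subschemes and under $X\mapsto X[M]$.

One might still hope that the sequence is exact for all separated varieties. It is not.

\subsection{Theorem}\label{thm:example}
{\it
There is a proper integral complex variety $X$ of dimension $4$ with an open cover $X=U\cup V$ for which the sequence
$$GW_0(X)\to GW_0(U)\oplus GW_0(V)\to GW_0(U\cap V)$$
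is not exact.
}
\vspace{2ex}

The implication (a)$\Rightarrow$(b) of theorem \ref{thm:main} is a special case of corollary \ref{cor:MV}, which allows shifted dualities, coefficients in line bundles and non-commutative structure sheaves. It comes from the next theorem, proved in \S\ref{sec:loc} and \S\ref{sec:neg}. Here $\GW^n(X\on Z,L)$ is the Grothendieck-Witt spectrum of bounded complexes of vector bundles which are acyclic outside $Z$, for the duality with values in $L[n]$.

\subsection{Theorem \rm (Localization and Zariski excision)}\label{thm:locintro}
{\it
Let $X$ be a quasi-compact algebraic stack with affine diagonal, finite cohomological dimension and the resolution property. Let $L$ be a line bundle, $n\in\Z$, and $Z\subset X$ a closed subset with quasi-compact complement. Then
$$\GW^n(X\on Z,L)\to\GW^n(X,L)\to\GW^n(X-Z,L)$$
is a homotopy fibration, and $\GW^n(X\on Z,L)\to\GW^n(U\on Z,L)$ is an equivalence for every quasi-compact open $U\supset Z$.
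}
\vspace{2ex}

This applies to the quotient stack of a quasi-projective scheme over a field by a linearized action of a linearly reductive group \cite{Tho87}, and so to equivariant symmetric bundles.

For (c)$\Rightarrow$(a), we observe that the sequences (\ref{eq:MV0}) force the ideal of locally trivial classes to be nilpotent, with an exponent independent of $M$. In \S\ref{sec:nec} we show that no such exponent exists without the resolution property.

\subsection{Theorem \rm (Non-nilpotence)}\label{thm:nil}
{\it
Let $X$ be a quasi-compact and quasi-separated scheme without the resolution property. For every $n\geq1$ there are a finitely presented $O_X$-module $M$ and classes $z_1,\dots,z_n\in GW_0(X[M])$, each vanishing on every affine open subscheme, such that $z_1\cdots z_n$ has non-zero image in the Grothendieck group $K_0(\Vect X[M])$ of vector bundles.
}
\vspace{2ex}

Since \cite{S}, descent has been established in much greater generality for theories defined by perfect complexes. Schlichting proved Nisnevich descent in the presence of $\frac12$ and an ample family \cite[Theorem 9.6]{Sch17}. Calm\`es, Harpaz and Nardin proved it for all quasi-compact and quasi-separated schemes \cite[Corollary 4.4.2]{CHN}, and Hoyois and Land for derived algebraic spaces \cite{HL}. These results concern symmetric {\em bundles} only through a comparison theorem, and the one in \cite[Proposition 4.6.1]{CHN} again assumes an ample family. Marlowe and Schlichting compare any exact category with duality with its derived category \cite{MS}. This suggests another route to (a)$\Rightarrow$(b), but we argue directly, replacing the line bundles in the proofs of \cite{S} by vector bundles.

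In $K$-theory, sufficiency of the resolution property is due to Thomason, see \cite[\S2]{Tot}, and the plane with doubled origin is the standard example where vector bundles give the wrong groups \cite[Exercise 8.6]{TT}. The closest earlier result to our converse is Totaro's theorem that a {\em smooth} scheme has the resolution property if $K_0(\Vect X)\to K_0(X)$ is surjective \cite[\S8]{Tot}. Corollary \ref{cor:K} gives a $K$-theoretic criterion with no regularity or noetherian assumption.

The proof of theorem \ref{thm:nil} uses frame bundles, as do \cite{Tot} and \cite{Gro17}, and traces of the kind familiar from the $K$-theory of square-zero extensions \cite{DM}, \cite{LM}. The step which joins them is a strengthening of Serre's criterion for affineness, proposition \ref{prop:Serre}. The thickenings are essential to this argument. We do not know whether Mayer-Vietoris for the open subsets of $X$ alone implies the resolution property.

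The variety of theorem \ref{thm:example} necessarily lacks the resolution property; compare \cite[Question 1]{Tot}. It is built from a fan of the kind used by Eikelberg \cite{Eik} to obtain toric varieties without line bundles, see also \cite{Pay}. Ruling out bundles by Bogomolov's inequality and flatness goes back to Voisin's work on complex tori \cite{Voi}. The numerical input is modeled on Moishezon threefolds with a big divisor of negative self-intersection, as in \cite{Ogu}.

\subsection*{Prerequisites}
We use the general theorems of \cite{S} on exact categories with weak equivalences and duality. They are recalled in \ref{subsec:tools} and \ref{subsec:cone}, with the numbering of the arXiv version. The proofs of theorems \ref{thm:nil} and \ref{thm:example} involve no higher $K$-theory and do not depend on \S\S\ref{sec:ext}--\ref{sec:neg}.

\section{Koszul complexes and extension of complexes}\label{sec:ext}

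In this section we extend maps and complexes from an open subset, using the resolution property in place of an ample family.

\subsection{Conventions}\label{subsec:conv}
In \S\S\ref{sec:ext}--\ref{sec:neg}, $X$ is a stack as in theorem \ref{thm:locintro}. Finite cohomological dimension means that there is a $d$ with $H^i(X,M)=0$ for all $i>d$ and all quasi-coherent $M$. A quasi-compact and quasi-separated scheme with the resolution property satisfies these hypotheses, because its diagonal is affine \cite[Proposition 1.3]{Tot}, \cite{Gro17}. The hypotheses pass from $X$ to $X'$ along any quasi-affine morphism $f:X'\to X$, since $f^*f_*M\to M$ is surjective and $R^if_*=0$ for large $i$.

We fix a quasi-compact open immersion $j:U\subset X$ and a quasi-coherent $O_X$-algebra $\A=\A_X$. All modules are quasi-coherent left modules, and complexes are graded cohomologically. A {\em chart} is a smooth map from an affine scheme to $X$. An {\em $\A$ vector bundle} is an $\A$-module which is finitely generated projective on every chart. It is {\em induced} if it is isomorphic to $\A\otimes E$ for a vector bundle $E$ on $X$. These modules form categories $\Indu(\A)\subset\Vect(\A)$, and $\sPerf(\A)=\Ch^b\Vect(\A)$ is the category of {\em strictly perfect} complexes. A {\em $U$-quasi-isomorphism} is a map which is a quasi-isomorphism over $U$. The terms $U$-acyclic and $U$-surjective have the analogous meaning.

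The resolution property and the quasi-compactness of $U$ give the following.
\begin{itemize}
\item[(R1)] If $N\to G$ is a $U$-surjective map of $O_X$-modules and $j^*G$ is of finite type, there is a vector bundle $E$ with a map $E\to N$ such that $E\to G$ is $U$-surjective. The same holds for $\A$-modules, with $\A\otimes E$ in place of $E$.
\item[(R2)] If $T$ is an $O_X$-module of finite type with $j^*T=0$, there is a $U$-surjective map $t:E\to O_X$ from a vector bundle with $t(E)\,T=0$.
\end{itemize}
For (R2), apply (R1) to the inclusion of the annihilator of $T$ in $O_X$.

\subsection{Lattices}
A {\em lattice} is a bounded complex $K$ of vector bundles on $X$ with a $U$-quasi-isomorphism $\eps:K\to O_X$. We also write $\eps$ for the induced map $F\otimes K\to F$. A tensor product of lattices is a lattice. Every $U$-surjective map $s:E\to O_X$ from a vector bundle defines a lattice
$$K(s)=(\cdots\to\Lambda^3E\to\Lambda^2E\stackrel{\partial}{\to}E),\qquad\eps=s,$$
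with $E$ in degree $0$ and the Koszul differential.

\subsection{Lemma}\label{lem:lattice}
{\it
Let $F$ be a strictly perfect complex and $M$ a bounded complex of $\A$-modules.
\begin{itemize}
\item[(a)] For every chain map $f:j^*F\to j^*M$ there are a lattice $K$ and a chain map $g:F\otimes K\to M$ with $j^*g=f\circ j^*\eps$.
\item[(b)] For every chain map $f:F\to M$ with $j^*f=0$ there is a lattice with $f\eps=0$.
\item[(c)] If $M$ is $U$-acyclic, then for every chain map $f:F\to M$ there is a lattice such that $f\eps$ is null-homotopic.
\item[(d)] For every map $f:j^*F\to j^*M$ in $D^b\Qcoh(\A_U)$ there are a lattice $K$ and a chain map $g:F\otimes K\to M$ with $j^*g=f\circ j^*\eps$ in $D^b\Qcoh(\A_U)$.
\end{itemize}
}

\subsection*{\it Proof}
Let $G=Z^0\sHom_\A(F,M)$ be the quasi-coherent $O_X$-module of chain maps. For (b), apply (R2) to $O_X\cdot f\subset G$ and take $K(t)$.

In (a), the map $f$ is a global section of $j_*j^*G$. The projection $G\times_{j_*j^*G}O_X\to O_X$ is an isomorphism over $U$. By (R1) there are a $U$-surjective $s:E\to O_X$ and a map $\ffi:E\to G$ with $\ffi=s\cdot f$ over $U$. The image $T$ of $\ffi\partial:\Lambda^2E\to G$ is of finite type and vanishes on $U$. Choose $t:E'\to O_X$ as in (R2), and replace $(E,s,\ffi)$ by $(E'\otimes E,\,t\otimes s,\,t\otimes\ffi)$. The new map $\ffi\partial$ sends $(x\otimes e)\wedge(x'\otimes e')$ to
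$$t(x)t(x')\bigl(s(e)\ffi(e')-s(e')\ffi(e)\bigr)=0.$$
So $\ffi$ is now a chain map $K(s)\to G\subset\sHom_\A(F,M)$, and we let $g$ be its adjoint.

We prove (c) by induction on the length of $M$. If $M$ is concentrated in one degree, then $j^*M=0$ and (b) applies. Otherwise let $b$ be the top degree of $M$. The map $\sHom_\A(F^b,M^{b-1})\to\sHom_\A(F^b,M^b)$ is $U$-surjective. Apply (R1) to its pull-back along the section $f^b$. This gives a $U$-surjective $s:E\to O_X$ and a map $h:F^b\otimes E\to M^{b-1}$ with $dh=f^b\otimes s$. Extend $h$ by zero to a map $F\otimes K(s)\to M$ of degree $-1$. The chain map $f\eps-(dh+hd)$ vanishes in degree $b$. It therefore factors through the canonical truncation $\tau^{\leq b-1}M$, which is $U$-acyclic and shorter than $M$.

For (d), write $f=q^{-1}p$ with chain maps $p:j^*F\to N$ and $q:j^*M\to N$, where $N$ is bounded and $q$ is a quasi-isomorphism. Apply (c) to the map $F\to j_*\operatorname{cone}(q)$ defined by $p$. We find a lattice for which $p\circ j^*\eps$ factors through $q$ up to homotopy. Now use (a).
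\Qed
\vspace{2ex}

A complex of $\A$-modules is {\em perfect} if it is quasi-isomorphic to a bounded complex of finitely generated projective modules on each member of some cover by charts. The next lemma is well known for $\A=O_X$.

\subsection{Lemma}\label{lem:perfect}
{\it
Every bounded perfect complex $M$ of $\A$-modules is the target of a quasi-isomorphism from a strictly perfect complex.
}

\subsection*{\it Proof}
Suppose that $F\to M$ is a map from a strictly perfect complex in degrees $>i$ whose cone $N$ has no cohomology in degrees $>i$. For large $i$ we can take $F=0$. Since $N$ is perfect, $H^iN$ is of finite type. By (R1), applied with $U=X$, there is a map $\A\otimes E\to Z^iN$ which is onto $H^iN$. Attaching $\A\otimes E$ to $F$ in degree $i$ lowers $i$ by one. In the limit we obtain a quasi-isomorphism $F\to M$ from a bounded above complex of $\A$ vector bundles. On each of finitely many charts covering $X$, the complex $F$ is homotopy equivalent to a bounded complex of projectives. Hence $\tau^{\geq a}F$ is strictly perfect for $a\ll0$. As $M$ is bounded, $F\to M$ factors through a quasi-isomorphism $\tau^{\geq a}F\to M$ for $a\ll 0$.
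\Qed

\subsection{Proposition}\label{prop:ext}
{\it
Let $\cP$ be $\Vect(\A)$ or $\Indu(\A)$. Let $B\in\sPerf(\A_U)$ be a complex whose class in $K_0(\Vect\A_U)$ lies in the subgroup generated by $j^*\cP$. Then there is a quasi-isomorphism $j^*F\to B$ with $F\in\Ch^b\cP$.
}

\subsection*{\it Proof}
Let $\T\subset\T'\subset D^b\Qcoh(\A_U)$ be the full subcategories of objects isomorphic to some $j^*F$ with $F\in\Ch^b\cP$, and to some strictly perfect complex, respectively. Both are triangulated, by lemma \ref{lem:lattice} (d) applied to $U\subset X$ and to $U\subset U$.

We show that every object of $\T'$ is a direct factor, in $\T'$, of an object of $\T$. Such direct factors are closed under shifts and cones, so it is enough to treat an $\A_U$ vector bundle $G$. By (R1), for every $r\geq 1$ there is an exact sequence
$$0\to G_r\to j^*F_{r-1}\to\cdots\to j^*F_0\to G\to0$$
with the $F_i$ induced and $G_r$ an $\A_U$ vector bundle. For every $\A_U$-module $N$ we have
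$$\Ext^r_{\Qcoh(\A_U)}(G,N)=H^r(U,\sHom_\A(G,N)).$$
Indeed, the right side is a $\delta$-functor in $N$, and it is effaced by $N\subset p_*p^*N$, where $p$ is a surjective chart of $U$; note that $p$ is an affine morphism. So $\Ext^r(G,G_r)=0$ for large $r$. Then $G\oplus G_r[r-1]$ is isomorphic to the complex $j^*F_{r-1}\to\cdots\to j^*F_0$, which lies in $\T$ because its terms do.

By Thomason's theorem on dense subcategories \cite[Theorem 2.1]{Tho97}, an object of $\T'$ belongs to $\T$ as soon as its class lies in the image of $K_0(\T)\to K_0(\T')$. Thus $B\cong j^*F$ in the derived category for some $F\in\Ch^b\cP$. Lemma \ref{lem:lattice} (d), with $M=j_*B$, gives a quasi-isomorphism $j^*(F\otimes K)\to B$.
\Qed
\vspace{2ex}

For a closed subset $Z\subset X$ with quasi-compact complement, $\sPerf(\A\on Z)$ denotes the category of strictly perfect complexes which are acyclic on $X-Z$.

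\subsection{Proposition}\label{prop:supp}
{\it
If $Z\subset U$, then for every $B\in\sPerf(\A_U\on Z)$ there is a quasi-isomorphism $j^*F\to B$ with $F\in\sPerf(\A_X\on Z)$.
}

\subsection*{\it Proof}
Let $B\to\check C(B)$ be the \v Cech resolution for a surjective chart of $U$, and put $M=j_*\check C(B)$. Over $U$, this complex is quasi-isomorphic to $B$. Over a chart of $X-Z$, it is the total complex of the sections of $B$ on a sequence of affine schemes lying over $U-Z$, because the diagonal of $X$ is affine. So it is acyclic there. Hence $M$ is perfect, and quasi-isomorphic to the bounded complex $\tau^{\leq c}M$ for large $c$. Lemma \ref{lem:perfect} yields $F\in\sPerf(\A_X\on Z)$ with $j^*F\cong B$ in the derived category. By lemma \ref{lem:lattice} (d) there is a quasi-isomorphism $j^*(F\otimes K)\to B$, and $F\otimes K$ is still acyclic on $X-Z$.
\Qed

\section{Localization and Zariski excision for Grothendieck-Witt spaces}\label{sec:loc}

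In this section we prove theorem \ref{thm:locintro} on the level of spaces. From now on $\A$ carries an involution, $L$ is a line bundle on $X$, and $n\in\Z$.

The duality $F\mapsto\sHom_\A(F^{op},\A\otimes L[n])$ and the symmetric cone of \cite[7.4, 7.5, 8.1]{S} are given by formulas on sections, which we read on charts. They make $(\sPerf(\A\on Z),\quis)$ into an exact category with weak equivalences and duality which has a symmetric cone. Its Grothendieck-Witt space is $GW^n(\A\on Z,L)$. We omit $n$ and $L$ from the notation when they are fixed, and we omit $Z$ if $Z=X$. The homotopy groups of $GW^0(O_X,O_X)$ are the groups $GW_i(X)$, $i\geq0$, by \cite[3.8, 6.5]{S}. We give $\Ch^b\Indu(\A)$, which is closed under the duality, the degree-wise split exact structure.

\subsection{Reminder}\label{subsec:tools}
Call a map of Grothendieck-Witt spaces an {\em inclusion of components} if it is injective on $\pi_0$ and bijective on $\pi_i$ for $i\geq1$. Let $(\C,w)$ and $(\D,w)$ be exact categories with weak equivalences and duality which have symmetric cones. Assume that they are categories of complexes \cite[5.4]{S}. This means that they are closed under shifts, cones and degree-wise split extensions, that such extensions are exact, and that homotopy equivalences are weak equivalences. All categories below are of this kind.

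\begin{itemize}
\item[(F)] \cite[Theorem 4.2]{S}. Let $v\supset w$ be a set of weak equivalences closed under the duality, and $\C^v$ the category of $v$-acyclic objects. Then $GW(\C^v,w)\to GW(\C,w)\to GW(\C,v)$ is a homotopy fibration.
\item[(C)] \cite[Theorem 4.10]{S}. Let $\C'\subset\C$ consist of the objects with class in a given subgroup of $K_0(\C,w)$ closed under the duality. Then $GW(\C',w)\to GW(\C,w)$ is an inclusion of components.
\end{itemize}
Let $\Phi:\C\to\D$ be an exact form functor, given degree-wise by an additive functor $\Phi_0:\C_0\to\D_0$. Suppose that $\Phi$ detects weak equivalences and has invertible duality compatibility map. Then $GW(\Phi)$ is a homotopy equivalence in each of the following cases.
\begin{itemize}
\item[(A1)] \cite[Theorem 5.1, Lemma 5.5]{S}. Every object of $\D$ is the target of a weak equivalence from an object $\Phi F$. For every $f:\Phi F\to\Phi G$ there are an exact functor $\Lambda:\C\to\C$, a natural weak equivalence $\lambda:\Lambda\to id$ and a map $g:\Lambda F\to G$ with $\Phi g=f\circ\Phi\lambda$. For every $g$ with $\Phi g=0$ there is such a pair $(\Lambda,\lambda)$ with $g\lambda=0$.
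\item[(A2)] \cite[Theorem 5.11]{S}. We have $\C=\Ch^b\C_0$ and $\D=\Ch^b\D_0$ with the degree-wise split exact structures. The functor $\Phi_0$ is full and essentially surjective. If $\Phi_0f=0$, then $fe=0$ for some map $e$ with $\Phi_0e$ invertible.
\end{itemize}
The last two conditions of (A1) are automatic for fully faithful $\Phi$.

\subsection{Theorem \rm (Localization)}\label{thm:loc}
{\it
For $Z=X-U$ there is a homotopy fibration
$$GW^n(\A_X\on Z,L)\to GW^n(\A_X,L)\to GW^n(\A_U,j^*L).$$
}

\subsection{Theorem \rm (Zariski excision)}\label{thm:exc}
{\it
Let $Z\subset X$ be closed with quasi-compact complement. If $Z\subset U$, then restriction is a homotopy equivalence
$$GW^n(\A_X\on Z,L)\stackrel{\sim}{\longrightarrow}GW^n(\A_U\on Z,j^*L).$$
}

Localization follows from the next proposition, whose second case is needed in \S\ref{sec:neg}.

\subsection{Proposition}\label{prop:comp}
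{\it
For $\cP=\Vect(\A)$ and for $\cP=\Indu(\A)$, the map
$$GW(\Ch^b\cP,\,U\text{-}\quis)\to GW(\sPerf(\A_U),\quis)$$
is an inclusion of components.
}

\subsection*{\it Proof}
Let $\D\subset\sPerf(\A_U)$ consist of the complexes with class in the subgroup generated by $j^*\cP$. By (C), it suffices to check (A1) for $j^*:\Ch^b\cP\to\D$. The first condition is proposition \ref{prop:ext}. The other two are lemma \ref{lem:lattice} (a) and (b), with $\Lambda F=F\otimes K$ and $\lambda=\eps$.
\Qed

\subsection*{\it Proof of theorem \ref{thm:loc}}
Apply (F) to the quasi-isomorphisms and the $U$-quasi-isomorphisms in $\sPerf(\A_X)$. By proposition \ref{prop:comp}, replacing the base of the resulting fibration by $GW(\A_U)$ does not change the homotopy fibre.
\Qed

\subsection*{\it Proof of theorem \ref{thm:exc}}
Restriction to $U$ detects quasi-isomorphisms in the category $\sPerf(\A_X\on Z)$, and this category is stable under tensor product with lattices. So (A1) holds by proposition \ref{prop:supp} and lemma \ref{lem:lattice} (a), (b).
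\Qed

\section{Negative degrees and the Mayer-Vietoris sequence}\label{sec:neg}

We now deloop the spaces of \S\ref{sec:loc}, following the plan of \cite[\S10]{S} with induced modules in place of sums of line bundles.

\subsection{Cone and suspension}\label{subsec:cone}
Let $C$ be the ring of row- and column-finite $\mathbb{N}\times\mathbb{N}$ integer matrices, and $S$ its quotient by the ideal $M_\infty$ of finite matrices. Both are flat over $\Z$, and transposition is an involution on them. Put $C\A=C\otimes_\Z\A$ and $S\A=S\otimes_\Z\A$. Let $e\in C$ be the matrix unit at $(0,0)$, and consider the exact functors
$$\iota=Ce\otimes_\Z-,\qquad\kappa=eC\otimes_C-,\qquad\rho=S\otimes_C-$$
from $\A$- to $C\A$-modules, from $C\A$- to $\A$-modules, and from $C\A$- to $S\A$-modules. The following facts are shown in \cite[10.1, 10.3, proofs of 10.4 and 10.7]{S}. They are identities between bimodules over $\Z$ and $C$, and so they hold over any $X$.
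\begin{itemize}
\item[(i)] On strictly perfect complexes, $\iota$ and $\rho$ are form functors with invertible duality compatibility maps, and $\rho\iota=0$.
\item[(ii)] The functor $\kappa$ is right adjoint to $\iota$, the unit $id\to\kappa\iota$ is an isomorphism, and $0\to\iota\kappa N\to N\to\rho N\to0$ is exact.
\item[(iii)] There is a non-singular exact form functor $\Psi$ from $\sPerf(C\A)$ to itself with $id\perp\Psi\cong\Psi$. Hence $GW(C\A)$ is contractible and $K_0(\Vect C\A)=0$.
\end{itemize}

\subsection{Theorem}\label{thm:deloop}
{\it
For every closed $Z\subset X$ with quasi-compact complement, $\iota$ and $\rho$ induce a homotopy fibration with contractible total space
$$GW(\A\on Z)\to GW(C\A\on Z)\to GW(S\A\on Z).$$
}

\subsection*{\it Proof}
By theorem \ref{thm:loc} we may assume $Z=X$. Let $v$ be the set of maps in $\sPerf(C\A)$ which $\rho$ turns into quasi-isomorphisms. We identify the fibre and the base in (F).

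Let $N\in\sPerf(C\A)^v$. By (ii), $\iota\kappa N\to N$ is a quasi-isomorphism. On a chart, $\iota$ is fully faithful on derived categories and preserves direct sums, and $N$ is compact. Therefore $\kappa N$ is compact on each chart, that is, $\kappa N$ is perfect. Lemma \ref{lem:perfect} gives a quasi-isomorphism $F\to\kappa N$ with $F$ strictly perfect, and hence a quasi-isomorphism $\iota F\to N$. Thus (A1) applies to the fully faithful functor $\iota:\sPerf(\A)\to\sPerf(C\A)^v$, and the fibre is $GW(\A)$.

For the base, consider the commutative square
$$\begin{array}{ccc}
GW(\Ch^b\Indu(C\A),v)&\stackrel{\rho}{\longrightarrow}&GW(\Ch^b\Indu(S\A),\quis)\\
\downarrow&&\downarrow\\
GW(\sPerf(C\A),v)&\stackrel{\rho}{\longrightarrow}&GW(\sPerf(S\A),\quis).
\end{array}$$
The left map is an equivalence by (A1), because of (iii) and proposition \ref{prop:ext} with $U=X$. The right map is an inclusion of components by proposition \ref{prop:comp}. For $R=C,S$ and vector bundles $E,E'$, flatness of $R$ gives
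$$\operatorname{Hom}_{R\A}(R\A\otimes E,\,R\A\otimes E')=R\otimes_\Z\Gamma(X,\A\otimes E^\vee\otimes E').$$
So $\rho:\Indu(C\A)\to\Indu(S\A)$ is full, and it is clearly essentially surjective. A map $f$ with $\rho f=0$ has coefficients in $M_\infty$. It is killed by precomposition with right multiplication by a diagonal matrix $(0,\dots,0,1,1,\dots)$, whose image in $S$ is $1$. By (A2), the top map is an equivalence. Hence the bottom map is an inclusion of components, which proves the theorem.
\Qed

\subsection{Definition}
The spectrum $\GW^n(\A\on Z,L)$ is the sequence of spaces $GW^n(S^k\A\on Z,L)$, $k\geq0$, with the bonding equivalences provided by theorem \ref{thm:deloop}. For $\A=O_X$ we write $X$ in place of $\A$. For schemes with an ample family this is \cite[Definition 10.9]{S}. The homotopy groups of $\GW^0(X,O_X)$ are the groups $GW_i(X)$, where $GW_{-k}(X)=GW_0(S^kO_X)$ for $k\geq0$.

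\subsection*{\it Proof of theorem \ref{thm:locintro}}
Apply theorems \ref{thm:loc} and \ref{thm:exc} to all the algebras $S^k\A$. This proves the theorem with any $\A$ in place of $O_X$.
\Qed

\subsection{Corollary \rm (Mayer-Vietoris for open covers)}\label{cor:MV}
{\it
Let $X$ be as in theorem \ref{thm:locintro}, and let $X=U\cup V$ with $U,V$ quasi-compact and open. For every quasi-coherent algebra with involution $\A$, every line bundle $L$ and every $n\in\Z$, the square
$$\begin{array}{ccc}
\GW^n(\A_X,L)&\longrightarrow&\GW^n(\A_U,L)\\
\downarrow&&\downarrow\\
\GW^n(\A_V,L)&\longrightarrow&\GW^n(\A_{U\cap V},L)
\end{array}$$
is homotopy cartesian. The associated long exact sequence is a sequence of $GW_0(X)$-modules.
}

\subsection*{\it Proof}
The vertical homotopy fibres are the spectra of $X$ and of $U$ with support in $X-V\subset U$, and these agree by excision. Tensor product with a symmetric bundle on $X$ is a form functor which commutes with restriction, $\iota$ and $\rho$. It therefore acts on the long exact sequence. By additivity \cite[Theorem 3.3]{S}, a metabolic bundle acts like the hyperbolic bundle of its Lagrangian. So the action factors through $GW_0(X)$.
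\Qed

\section{Traces and the necessity of the resolution property}\label{sec:nec}

In this section $X$ is an arbitrary quasi-compact and quasi-separated scheme. We prove theorem \ref{thm:nil} and deduce theorem \ref{thm:main}. We will use that quasi-coherent cohomology on such a scheme commutes with filtered colimits, and that every quasi-coherent module is a filtered colimit of finitely presented ones.

\subsection{Lemma}\label{lem:P}
{\it
There is a faithfully flat affine morphism $\pi:P\to X$ with the following properties.
\begin{itemize}
\item[(a)] For every vector bundle $E$ on $X$, the bundle $\pi^*E$ is a direct factor of a free $O_P$-module of finite rank.
\item[(b)] $H^1(P,O_P)=0$.
\item[(c)] If $P$ is quasi-affine, then $X$ has the resolution property.
\end{itemize}
}

\subsection*{\it Proof}
We use two kinds of faithfully flat affine $X$-schemes. The first is the frame bundle of a vector bundle $E$ of constant rank $d$. Its algebra is the colimit over $k$ of the modules $\Sym((E^\vee)^{d})\otimes(\det E)^{k}$ along multiplication by the determinant. The second is the $E$-torsor attached to a vector bundle $E$ and a class $\xi\in H^1(X,E)$. Its algebra is $\operatorname{colim}_k\Sym^kF$, where $0\to O_X\to F\to E^\vee\to0$ is the extension given by $\xi$. As modules, both algebras are filtered colimits of vector bundles.

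Let $R$ be the tensor product of all these algebras, with $E$ running through a set of representatives of the isomorphism classes. Put $P=\Spec R$. Then $R$ is a filtered colimit of finite tensor products, each of which is faithfully flat and a filtered colimit of vector bundles. Hence $\pi$ is faithfully flat, and the following holds.
\begin{itemize}
\item[($*$)] For quasi-coherent $G$, every class in $H^i(X,G\otimes R)$ comes from $H^i(X,G\otimes E)$ for some map $E\to R$ from a vector bundle.
\end{itemize}

Property (a) holds because every vector bundle is a direct factor of one of constant rank. By ($*$), a class in $H^1(X,R)$ is the image of some $\xi\in H^1(X,E)$. The map $E\to R$ factors through $E\otimes R$, and $\xi$ vanishes in $H^1(X,E\otimes R)=H^1(P,\pi^*E)$, since its torsor has a section over $P$. This proves (b).

For (c), let $G$ be quasi-coherent and let $G'\subset G$ be the sum of the images of all maps from vector bundles. By ($*$), a global section of $\pi^*G$ comes from a section of some $G\otimes E$, that is, from a map $E^\vee\to G$. It is therefore a section of $\pi^*G'$. If $P$ is quasi-affine, $\pi^*G$ is generated by global sections. Then $\pi^*G'=\pi^*G$, and so $G'=G$.
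\Qed
\vspace{2ex}

Serre's criterion says that a quasi-compact scheme is affine if $H^1$ vanishes on all quasi-coherent modules \cite[Tag 01XF]{St}. We show that a uniform nilpotence of $H^1$ is enough, once $H^1$ of the structure sheaf vanishes.

\subsection{Proposition}\label{prop:Serre}
{\it
Let $P$ be a quasi-compact and quasi-separated scheme with $H^1(P,O_P)=0$, and put $A=\Gamma(P,O_P)$. Suppose there is an $r\geq1$ such that $\lambda(\xi)^r=0$ for every quasi-coherent module $G$, every $\xi\in H^1(P,G)$ and every $A$-linear map $\lambda:H^1(P,G)\to B$ to a commutative $A$-algebra. Then $P$ is affine.
}

\subsection*{\it Proof}
Let $f:P\to\Spec A$ be the canonical map. For a commutative $A$-algebra $B$, write $P_B$ for the base change and $u_B:B\to\Gamma(P_B,O)$ for the unit.

{\em Step 1. The $A$-modules $\ker u_B$ and $\coker u_B$ are of the form $H^1(P,G)$.}
Choose a presentation $A^{(J)}\to A^{(I)}\to B\to0$ of the $A$-module $B$. It gives exact sequences
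$$0\to G_1\to O_P^{(I)}\to O_P\otimes_AB\to0,\qquad 0\to G_2\to O_P^{(J)}\to G_1\to0.$$
We have $H^0(O_P^{(I)})=A^{(I)}$ and $H^1(O_P^{(I)})=0$, and likewise for $J$. The first sequence shows that $H^1(G_1)=\coker u_B$, and that $H^0(G_1)$ is the preimage of $\ker u_B$ in $A^{(I)}$. The second then shows that $H^1(G_2)=\ker u_B$.

{\em Step 2. If the $A$-algebra $k$ is a field, then $P_k=\Spec k$.}
A $k$-vector space which, as an $A$-module, is of the form $H^1(P,G)$ must be zero. Otherwise some linear form on it takes the value $1$, contrary to the hypothesis. Since $P_k\to P$ is affine, this applies to $H^1$ of every quasi-coherent module on $P_k$. So $P_k$ is affine by Serre's criterion. By step 1 it also applies to $\ker u_k$ and $\coker u_k$, so $u_k$ is bijective.

In particular, $f$ and all its base changes are bijective.

{\em Step 3. The map $f$ is open.}
Let $W\subset P$ be an affine open subset with complement $Z$. As $Z$ is quasi-compact, $f(Z)$ is closed if it is stable under specialization \cite[Tag 05JL]{St}. Suppose that it is not. Then there is a prime $\mathfrak p\in f(Z)$ such that $W_{A/\mathfrak p}=\Spec D$ is non-empty. Let $\mathfrak j$ be the kernel of $A/\mathfrak p\to D$, and let $(B,\mathfrak m)$ be the localization of $A/\mathfrak p$ at a prime which is minimal over $\mathfrak j$. The non-zero ring $B/\mathfrak jB$ embeds in $\Gamma(W_B,O)$. Hence $W_B$ is non-empty, and its image in $\Spec B$ is $V(\mathfrak jB)=\{\mathfrak m\}$. Since $\mathfrak p\notin f(W)$, we have $\mathfrak m\neq0$.

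By bijectivity, $\Spec B-\{\mathfrak m\}$ is the image of $Z_B$, and so it is quasi-compact. Thus $\mathfrak m$ is the radical of an ideal $(t_1,\dots,t_l)$. Replacing the $t_i$ by powers, we may assume $t_i\in\mathfrak jB$. Put
$$B'=B/(t_1^{r+1},\dots,t_l^{r+1}).$$
The scheme $P_{B'}$ has one point, so it equals $W_{B'}$. Therefore $t_i\in\ker u_{B'}$. By step 1, the hypothesis applies to the inclusion $\ker u_{B'}\subset B'$, and it gives $t_i^r=0$ in $B'$. Hence the ideal $\mathfrak a=(t_1^r,\dots,t_l^r)$ of $B$ satisfies $\mathfrak a\subset\mathfrak m\mathfrak a$. By Nakayama's lemma, $\mathfrak a=0$. Since $B$ is a domain, this forces $\mathfrak m=0$, a contradiction.

We have shown that $f$ is a homeomorphism. The sheaf $f_*O_P$ is quasi-coherent with global sections $A$. So $f$ is an isomorphism.
\Qed

\subsection{The trace}\label{subsec:trace}
Let $\pi:P\to X$ be as in lemma \ref{lem:P}, and $A=\Gamma(P,O_P)$. By \ref{lem:P} (a) and (b), the functor $T(E)=\Gamma(P,\pi^*E)$ is an exact functor from vector bundles on $X$ to finitely generated projective $A$-modules. Moreover, the natural map
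$$T(E)\otimes_AH^1(P,G)\to H^1(P,\pi^*E\otimes G)$$
is an isomorphism for all quasi-coherent $G$.

Fix an integer $r\geq 1$, a quasi-coherent $O_X$-module $N$, and an $A$-linear map $\lambda:H^1(P,\pi^*N)\to B$ to a commutative $A$-algebra. Put $M=N^{\oplus r}$. A vector bundle $\tilde E$ on $X[M]$, with restriction $E$ to $X$, gives an exact sequence of $O_X$-modules
$$0\to E\otimes M\to\tilde E\to E\to0.$$
Pull it back to $P$, and compose the boundary map in cohomology with $\lambda$. We obtain a map $T(E)\to(T(E)\otimes_AB)^{r}$, that is, $B$-linear endomorphisms $\alpha_1,\dots,\alpha_r$ of $T(E)\otimes_AB$. They are natural in $\tilde E$. Since $\tilde E\mapsto T(E)\otimes_AB$ is exact and traces are additive, there is a homomorphism
$$\tau:K_0(\Vect X[M])\to B,\qquad[\tilde E]\mapsto\tr(\alpha_1\alpha_2\cdots\alpha_r).$$

\subsection*{\it Proof of theorem \ref{thm:nil}}
Put $r=3n$. By lemma \ref{lem:P} (c), the scheme $P$ is not affine. Proposition \ref{prop:Serre} therefore gives $\xi_0\in H^1(P,G)$ and $\lambda_0:H^1(P,G)\to B$ such that $b=\lambda_0(\xi_0)$ satisfies $b^r\neq0$. The class $\xi_0\in H^1(X,\pi_*G)$ comes from a class $\xi\in H^1(X,N)$ for some map $N\to\pi_*G$ with $N$ finitely presented. The adjoint map $\pi^*N\to G$ sends $\pi^*\xi$ to $\xi_0$. Composing with $\lambda_0$, we get a map $\lambda$ as in \ref{subsec:trace} with $\lambda(\pi^*\xi)=b$.

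Let $M=N^{\oplus r}$. Choose a \v Cech cocycle representing $\xi$, and let $\xi_1,\dots,\xi_r$ be its copies in the $r$ summands. For a tuple $\theta=(\theta_1,\dots,\theta_r)$ of integer $d\times d$ matrices, $1+\sum\theta_k\xi_k$ is a cocycle with values in $GL_d(O_X\oplus M)$, because $M^2=0$. Let $E(\theta)$ be the vector bundle on $X[M]$ which it defines. It is trivial on every affine open subset, since $\xi$ vanishes there. The cocycles show that
$$E(\theta)^\vee=E(-{}^t\theta),\qquad E(\theta)\otimes E(\theta')=E(\theta\otimes1+1\otimes\theta').$$
The extension of $O_X$-modules underlying $E(\theta)$ has class $\sum\theta_k\xi_k$, up to a sign which depends only on conventions. Hence, with a fixed sign,
$$\tau(E(\theta))=\pm\tr(\theta_1\cdots\theta_r)\,b^r.$$

For $1\leq i\leq n$, let $E_i=E(\theta)$ be the bundle of rank $3$ for which $\theta_{3i-2},\theta_{3i-1},\theta_{3i}$ are the matrix units $e_{12},e_{23},e_{31}$, and all other $\theta_k$ are zero. With $\Hyp$ denoting the hyperbolic bundle, put
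$$z_i=[\Hyp(E_i)]-[\Hyp(O^3)]\in GW_0(X[M]).$$
This class vanishes on every affine open subset. The image of $z_1\cdots z_n$ in $K_0(\Vect X[M])$ is
$$\prod_{i=1}^n\bigl([E_i]+[E_i^\vee]-6\,[O]\bigr).$$
Expand the product. For a term $F_1\otimes\cdots\otimes F_n$ with $F_i\in\{E_i,E_i^\vee,O\}$, the matrices $\theta_{3i-2},\theta_{3i-1},\theta_{3i}$ act on the $i$-th factor only. So the trace of $\theta_1\cdots\theta_r$ is a product of $n$ traces. The $i$-th of these is $\tr(e_{12}e_{23}e_{31})=1$ for $F_i=E_i$. It is $-\tr(e_{21}e_{32}e_{13})=0$ for $F_i=E_i^\vee$, and it is $0$ for $F_i=O$. Therefore $\tau$ takes the value $\pm b^r\neq0$ on the product.
\Qed
\vspace{2ex}

For a scheme $W$, let $I(W)\subset GW_0(W)$ be the ideal of classes which vanish on all affine open subschemes.

\subsection{Lemma}\label{lem:square}
{\it
Let $W=U\cup V$ be an open cover for which there is an exact sequence of $GW_0(W)$-modules (\ref{eq:MV0}). If $I(U)^k=0$ and $I(V)^k=0$, then $I(W)^{2k}=0$.
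}

\subsection*{\it Proof}
Write $\delta$ for the first map in (\ref{eq:MV0}). Any $x,y\in I(W)^k$ vanish on $U$ and on $V$. So $y=\delta(w)$ for some $w$, and $xy=\delta(x_{|U\cap V}\cdot w)=0$.
\Qed

\subsection*{\it Proof of theorem \ref{thm:main}}
If (a) holds, then $U\cup V$ in (b) is quasi-affine over $X$, and corollary \ref{cor:MV} applies to it by \ref{subsec:conv}. Clearly (b) implies (c). Assume (c), and cover $X$ by $m$ affine open subsets. Lemma \ref{lem:square} and induction on the number of affines give $I(X[M])^{2^{m-1}}=0$ for all finitely presented $M$. By theorem \ref{thm:nil}, $X$ has the resolution property.
\Qed
\vspace{2ex}

The same argument treats a single cover.

\subsection{Corollary}\label{cor:single}
{\it
Let $X=U\cup V$, where $U$ and $V$ are quasi-compact open subschemes with the resolution property. The covers $X[M]=U[M]\cup V[M]$ have an exact sequence of modules (\ref{eq:MV0}) for all finitely presented $M$ if and only if $X$ has the resolution property. If $U$ and $V$ are affine, this happens if and only if $U\cap V$ is affine.
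}

\subsection*{\it Proof}
By the preceding proof, there is a $k$, independent of $M$, with $I(U[M])^k=0$ and $I(V[M])^k=0$. The first claim now follows from lemma \ref{lem:square} and theorems \ref{thm:nil} and \ref{thm:main}.

Let $U$ and $V$ be affine. If $X$ has the resolution property, its diagonal is affine, and so is $U\cap V$. Conversely, let $U\cap V$ be affine, and write it as the union of the non-vanishing loci of $g_1,\dots,g_l\in\Gamma(V,O)$. The row $(g_1,\dots,g_l)$ is unimodular over $\Gamma(U\cap V,O)$. So a product of elementary matrices over this ring carries $(1,0,\dots,0)$ to $(1,g_1,\dots,g_l)$ and then to $(0,g_1,\dots,g_l)$. Gluing $O_U^{l+1}$ and $O_V^{l+1}$ by it, we get a vector bundle with a section whose non-vanishing locus is $U$. By lemma \ref{lem:P} (a), the affine scheme $\pi^{-1}U$ is a union of non-vanishing loci of global functions on $P$, and these loci are affine. The same holds for $\pi^{-1}V$. Hence $P$ is quasi-affine, and lemma \ref{lem:P} (c) applies.
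\Qed

\subsection{Corollary}\label{cor:K}
{\it
The scheme $X$ has the resolution property if and only if the map $K_0(\Vect X[M])\to K_0(X[M])$ to the Grothendieck group of perfect complexes is injective for every finitely presented $M$.
}

\subsection*{\it Proof}
If $X$ has the resolution property, so does $X[M]$, and the map is bijective \cite[\S2]{Tot}. For the converse, recall that the $K$-theory of perfect complexes has $K_0$-linear Mayer-Vietoris sequences \cite[Theorem 8.1]{TT}. As in the proof of theorem \ref{thm:main}, there is thus an $n$, independent of $M$, such that any product of $n$ classes vanishing on all affine open subsets is zero in $K_0(X[M])$. Now apply theorem \ref{thm:nil}.
\Qed

\section{Failure of Mayer-Vietoris for a proper variety}\label{sec:ex}

In this section we work over $\mathbb{C}$ and prove theorem \ref{thm:example}. We first construct a complete toric threefold on which bundles with vanishing Chern classes are trivial. We then force the Chern classes to vanish by a gluing. For toric varieties we refer to \cite{Ful}.

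\subsection{Three fans}\label{subsec:fans}
Let $e_1,e_2,e_3$ be the standard basis of $\Z^3$, with indices read modulo $3$, and put
$$u_i=5e_i+e_{i+1},\qquad v_i=-5e_i-e_{i-1},\qquad w_i=e_{i+1}-e_{i-1}.$$
These primitive vectors satisfy
\begin{equation}\label{eq:rel}
u_i+v_i=w_i,\qquad u_{i+1}+v_{i-1}=4w_i,\qquad|\det(w_i,u_i,u_{i+1})|=30.
\end{equation}
The convex hull of the $u_i$ and $v_i$ is an octahedron around $0$ with facets
$$\{u_1,u_2,u_3\},\quad\{v_1,v_2,v_3\},\quad\{u_i,u_{i+1},v_{i-1}\},\quad\{v_i,u_{i+1},v_{i-1}\}.$$
To see this, take the linear forms $\pm\frac16(1,1,1)$ and the cyclic permutations of $\frac1{20}(\pm3,5,-5)$. Each has the value $1$ on one of these triples, and smaller values on the other three vertices.

Let $Y_0$ be the toric variety of the fan over the faces of the octahedron. Let $Y_1\to Y_0$ be the star subdivision at $w_1,w_2,w_3$. Both are projective and $\Q$-factorial. By (\ref{eq:rel}), the two cones of $Y_0$ which contain $w_i$ have as their union the strictly convex cone
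$$\sigma_i=\langle u_i,u_{i+1},v_i,v_{i-1}\rangle.$$
This is the cone over a quadrilateral, with vertices in the order listed, and $w_i$ lies in its interior. Let $Y$ be the complete toric threefold with maximal cones
$$\sigma_i,\qquad\langle u_i,u_{i+1},e_1+e_2+e_3\rangle\quad(i=1,2,3),\qquad\langle v_1,v_2,v_3\rangle.$$
Its fan arises from that of $Y_0$ by merging three pairs of cones and subdividing $\langle u_1,u_2,u_3\rangle$. Finally, fix a smooth projective toric variety $\hat Y$ whose fan refines those of $Y$ and $Y_1$.

\subsection{Proposition}\label{prop:trivial}
{\it
Let $E$ be a vector bundle on $Y$ whose pull-back $\hat E$ to $\hat Y$ has $c_1(\hat E)=0$ and $\ch_2(\hat E)=0$ in $H^*(\hat Y,\Q)$. Then $E$ is trivial.
}
\vspace{2ex}

The proof needs a suitable polarization of $\hat Y$. On $Y_1$, write $D_x$ for the prime divisor of a ray generator $x$, and put
$$D=\sum_i(D_{u_i}+D_{v_i}),\qquad Q=\sum_iD_{w_i},\qquad A=D+\tfrac12Q,\qquad M=-D-2Q.$$
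We use the same letters for the pull-backs of these $\Q$-divisors to $\hat Y$.

\subsection{Lemma}\label{lem:H}
{\it
The divisor $M$ is nef on the support of $Q$. There is an ample $\Q$-divisor $H$ on $\hat Y$ such that every $N\in H^2(\hat Y,\mathbb{R})$ with $N^2H\geq0$ and $NH^2>0$ satisfies $NMQ>0$.
}

\subsection*{\it Proof}
We first compute on $Y_1$. By (\ref{eq:rel}), $A$ is the pull-back of the ample $\Q$-divisor on $Y_0$ whose polytope is defined by $\langle x,u_i\rangle\geq-1$ and $\langle x,v_i\rangle\geq-1$ for all $i$. Looking at a coordinate of maximal absolute value, we see that this polytope lies in the cube $|x_i|\leq\frac14$. As $A^3$ is six times its volume,
$$0<A^3\leq\tfrac34.$$
Over the affine toric variety of $\sigma_i$, the relations (\ref{eq:rel}) give $\Q$-linear equivalences
$$A\sim\tfrac32D_{u_i}\sim\tfrac32D_{v_i},\qquad M\sim6D_{u_{i+1}}\sim6D_{v_{i-1}}.$$
The divisors $D_{u_i}$ and $D_{v_i}$ are disjoint, and so are $D_{u_{i+1}}$ and $D_{v_{i-1}}$. It follows that $M$ is nef on $D_{w_i}$, and that $A^2Q=M^2Q=0$. Moreover $AMD_{w_i}=\frac32\cdot6\cdot\frac1{30}$. Using $Q=-\frac23(A+M)$, we obtain
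$$AMQ=\tfrac9{10},\qquad AQ^2=MQ^2=-\tfrac35.$$
Put $\beta=\frac{9}{10A^3}A+Q$. Then
$$\beta^2A=\frac{81}{100A^3}-\frac35\geq\frac{27}{25}-\frac35>0.$$

The linear forms $N\mapsto N\beta A$ and $N\mapsto NMQ$ agree on $A$ and on $Q$. Both are invariant under the group generated by $e_i\mapsto e_{i+1}$ and $e_i\mapsto-e_{-i}$. This group acts on $Y_1$. It permutes the six vectors $u_i,v_i$ transitively, and also the three vectors $w_i$. So the invariant divisor classes are spanned by $A$ and $Q$, and averaging shows that the two forms are equal on $Y_1$. By the projection formula they are equal on $\hat Y$. Call this linear form $\gamma$.

By the Hodge index theorem, for ample $H_0$ on $\hat Y$ the quadratic form $N^2H_0$ is non-degenerate with exactly one positive eigenvalue. As $A$ is nef, the form $N^2A$ has at most one positive eigenvalue. Since $\beta^2A>0$, it is negative semi-definite on $\beta^\perp=\ker\gamma$. Any $N\in\ker\gamma$ with $N^2A=0$ thus lies in its radical. Fix an ample $H_0$. For such an $N\neq0$ we have $NAH_0=0$ and $A^2H_0>0$, whence $N^2H_0<0$.

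By compactness of the unit sphere in $\ker\gamma$, the form $N^2H$ is therefore negative definite on $\ker\gamma$ for $H=A+\epsilon H_0$ and small rational $\epsilon>0$. This $H$ is ample, and $\gamma(H)>0$ for small $\epsilon$. The set of all $N$ with $N^2H\geq0$ and $NH^2>0$ is convex, contains $H$, and does not meet $\ker\gamma$. So $\gamma$ is positive on it.
\Qed

\subsection*{\it Proof of proposition \ref{prop:trivial}}
Let $F\subset\hat E$ be a saturated subsheaf of rank $k$, and let $Z\subset\hat Y$ be a component of the effective divisor $Q$. The map $\hat Y\to Y$ contracts $Z$ to the fixed point of one of the cones $\sigma_i$. So $\hat E_{|Z}$ is trivial. The map $\det F\to\Lambda^k\hat E$ does not vanish at the generic point of $Z$, because $F$ is saturated. Hence $(\det F)^{-1}_{|Z}$ has a non-zero section. Since $M$ is nef on $Z$, summing over the components gives
\begin{equation}\label{eq:neg}
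c_1(F)MQ\leq0.
\end{equation}

Suppose that $\hat E$ is not slope semistable with respect to the divisor $H$ of lemma \ref{lem:H}. Let $0=F_0\subset\cdots\subset F_s=\hat E$, $s\geq2$, be its Harder-Narasimhan filtration. Write $r_j$, $\xi_j$ and $\mu_j=\xi_jH^2/r_j$ for the rank, first Chern class and slope of $F_j/F_{j-1}$, so that $\mu_1>\cdots>\mu_s$. Bogomolov's inequality \cite[Theorem 7.3.1]{HuL} says that $2\ch_2(F_j/F_{j-1})H\leq\xi_j^2H/r_j$. As $\ch_2(\hat E)=0$, we get $\sum\xi_j^2H/r_j\geq0$. Put
$$N=\sum_j\mu_j\xi_j=\sum_{j<s}(\mu_j-\mu_{j+1})\,c_1(F_j),\qquad t=NH^2=\sum_jr_j\mu_j^2>0.$$
The second expression for $N$ uses $c_1(\hat E)=0$. The classes $\eta_j=\xi_j/r_j-\mu_jN/t$ satisfy $\eta_jH^2=0$. By the Hodge index theorem,
$$0\geq\sum_jr_j\,\eta_j^2H=\sum_j\xi_j^2H/r_j-N^2H/t.$$
Thus $N^2H\geq0$, and lemma \ref{lem:H} gives $NMQ>0$. This contradicts (\ref{eq:neg}).

So $\hat E$ is semistable, with $c_1=0$ and $\ch_2=0$. Such a bundle is an iterated extension of stable bundles with vanishing Chern classes \cite[Theorem 2]{Sim}, and these come from unitary representations of the fundamental group \cite{UY}. Now $\hat Y$ is simply connected and $H^1(\hat Y,O)=0$. Hence $\hat E$ is trivial. So is its direct image on the normal variety $Y$, which is $E$.
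\Qed

\subsection{The variety $X$}
Let $\phi$ be the finite toric endomorphism, of $Y$ and of $\hat Y$, given by multiplication by $2$ on $\Z^3$. It acts on $H^{2i}(\hat Y,\Q)$ by $2^i$, since the cohomology ring is generated by the invariant divisors. Let $\Gamma$ be an elliptic curve with two distinct points $b_0,b_1$, and put $\Gamma^\circ=\Gamma-\{b_0,b_1\}$. Define
$$X=(Y\times\Gamma)\big/\bigl((y,b_0)\sim(\phi(y),b_1)\bigr).$$
More precisely, $X$ is the push-out of the closed immersion $Y\times\{b_0,b_1\}\subset Y\times\Gamma$ along the finite map $(\phi,id)$ to $Y$.

Every affine toric open subset $\Spec R\subset Y$ is its own preimage under $\phi$. So each fibre of $(\phi,id)$ lies in an affine open subset $\Spec R\times\Gamma'$, where $\Gamma'\subset\Gamma$ is affine and contains $b_0$ and $b_1$. The push-out is therefore a scheme \cite{Fer}, \cite[Tag 0E25]{St}. It is covered by $Y\times\Gamma^\circ$ and the spectra of the rings
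$$\{f\in R\otimes O(\Gamma')\mid f(b_0)=\phi^*f(b_1)\}.$$
The domain $R\otimes O(\Gamma')$ is finite over this subring, which is thus finitely generated by the Artin-Tate lemma. So $X$ is an integral scheme of finite type and of dimension $4$. It is proper, because $Y\times\Gamma\to X$ is finite and surjective.

\subsection{Lemma}\label{lem:fibres}
{\it
Let $E$ be a vector bundle on $X$. Its pull-back $E_b$ to $Y\times\{b\}$ is trivial for every closed point $b\in\Gamma$.
}

\subsection*{\it Proof}
The class $\ch_i(\hat E_b)\in H^{2i}(\hat Y,\Q)$ does not depend on $b$. By construction, $E_{b_0}\cong\phi^*E_{b_1}$. So this class equals $2^i$ times itself, and it vanishes for $i>0$. Now apply proposition \ref{prop:trivial}.
\Qed

\subsection*{\it Proof of theorem \ref{thm:example}}
The divisor of the ray $e_1+e_2+e_3$ on $Y$ is $\Q$-Cartier, since the cones containing this ray are simplicial. It meets the invariant curve $\mathbb{P}^1\subset Y$ of the cone $\langle u_1,u_2\rangle$ and does not contain it. Hence there is a line bundle $L$ on $Y$ of some degree $d\neq0$ on this curve. Choose $b\in\Gamma^\circ$ such that $L'=O(b)$ has infinite order in $\operatorname{Pic}(\Gamma^\circ)$; only countably many points fail this condition. Put
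$$U=Y\times\Gamma^\circ,\qquad V=X-(Y\times\{b\}),\qquad y=(1-[L])(1-[L'])\in K_0(\Vect U).$$
The bundle $L'$ is trivial on $U\cap V$, so $y$ vanishes there. Therefore the element $(\Hyp(y),0)$ of $GW_0(U)\oplus GW_0(V)$ maps to zero in $GW_0(U\cap V)$.

Suppose that it comes from $GW_0(X)$. Forgetting the forms, we see that $y+y^\vee$ is the restriction of a difference of vector bundles on $X$. By lemma \ref{lem:fibres}, the restrictions of these bundles to $\mathbb{P}^1\times\Gamma^\circ$ are trivial on all fibres, and so they are pulled back from $\Gamma^\circ$. Now
$$K_0(\mathbb{P}^1\times\Gamma^\circ)=K_0(\Gamma^\circ)\oplus K_0(\Gamma^\circ)\,h,\qquad h=1-[O(1)],$$
and we have shown that $y+y^\vee$ restricts to the first summand. On the other hand, put $m=1-[L']$. Since $h^2=m^2=0$, we have $h^\vee=-h$ and $m^\vee=-m$, and $y$ restricts to $d\,mh$. So $y+y^\vee$ restricts to $2d\,mh$. As $m$ has infinite order, this is a non-zero element of the second summand, a contradiction.
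\Qed

\end{document}
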